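\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{\mathrm i}
\DeclareMathOperator{\Ad}{Ad}

\title[Snowflakes of Carnot groups in the optimal dimension]{Embedding snowflakes of Carnot groups with optimal distortion in the optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a nonabelian Carnot group of Hausdorff dimension $Q$. We prove that for all small $\eps>0$ the snowflake $(G,d_G^{1-\eps})$ embeds into $\R^{Q+1}$ with distortion $O_G(\eps^{-1/2})$. Neither the dimension nor the order of the distortion can be lowered. For the Heisenberg group the target is $\R^5$. Ryoo, extending work of Tao, obtained this distortion for $0<\eps<1/2$ in a dimension exponential in $Q$; we show that the least dimension for that whole range is $2Q+1$. We also prove that the balls of radius $R$ in a group of polynomial growth of degree $Q$ that is not virtually abelian embed into $\R^D$ with distortion $O(\sqrt{\log R})$ if and only if $D\ge Q+1$. The embeddings are limits of nested tubes, each obtained from the previous one by folding and by Nash twists.
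\end{abstract}
\maketitle

\section{Introduction}

For a metric space $(X,d)$, let $c_D(X,d)$ be the infimum of the numbers $L$ for which some $f:X\to\R^D$ satisfies
\[
d(x,y)\le |f(x)-f(y)|\le L\,d(x,y),\qquad x,y\in X.
\]
This is the least \emph{distortion} of $X$ in $\R^D$. When $0<\eps<1$, the metric space $(X,d^{1-\eps})$ is called a \emph{snowflake} of $X$.

A \emph{Carnot group} is a simply connected Lie group $G$ whose Lie algebra splits as $\g=V_1\oplus\dots\oplus V_s$, with $[V_1,V_j]=V_{j+1}$ and $V_{s+1}=0$. A norm on $V_1$ determines the left-invariant Carnot--Carath\'eodory distance $d_G$, obtained by minimizing the length of curves tangent to the left translates of $V_1$. The Hausdorff dimension of $(G,d_G)$ is $Q=\sum_j j\dim V_j$.

Tao \cite{Tao} proved that the snowflakes of the Heisenberg group $\mathbb H^3$ embed into a fixed Euclidean space with distortion $O(\eps^{-1/2})$. Ryoo \cite[Theorem 1.1]{Ryoo} extended this to every Carnot group $G$: there is an integer $D_G$ such that\footnote{We write $a\lesssim b$ or $a=O(b)$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. Subscripts record parameters on which $C$ may depend.}
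\begin{equation}\label{ryoo}
c_{D_G}(G,d_G^{1-\eps})\lesssim_G\eps^{-1/2},\qquad 0<\eps<1/2 .
\end{equation}
For nonabelian $G$ the order $\eps^{-1/2}$ is optimal even in Hilbert space \cite{ANT,NN,Ryoo2}. The dimension produced in \cite{Ryoo} is a large unspecified multiple of $23^Q$. Our main result gives the same distortion in every dimension larger than $Q$.

\begin{theorem}\label{main}
Let $G$ be a nonabelian Carnot group of Hausdorff dimension $Q$, let $D>Q$ be an integer, and let $0<\eps_0<1-Q/D$. Then
\[
c_D(G,d_G^{1-\eps})\lesssim_{G,D,\eps_0}\eps^{-1/2},\qquad 0<\eps\le\eps_0 .
\]
\end{theorem}

Noncommutativity is used only to ensure $D\ge\dim G+2$, so the theorem also holds for $G=\R^n$ when $D\ge n+2$. The restriction on $\eps_0$ is necessary, by the following quantitative form of a classical porosity argument (compare \cite{Luu}).

\begin{proposition}\label{threshold}
Let $G$ be a Carnot group, $0<\eps<1$ and $\beta=\eps/(1-\eps)$. If $(G,d_G^{1-\eps})$ embeds into $\R^D$ with distortion $L$, then
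\[
D-\frac{Q}{1-\eps}\ge\frac{\beta2^{-\beta}}{50L}.
\]
\end{proposition}

Together these statements determine the best dimension in the theorems of Tao and Ryoo.

\begin{corollary}
Let $G$ be a nonabelian Carnot group. The least $D_G$ for which \eqref{ryoo} holds is $2Q+1$. The least $D_G$ for which it holds for all sufficiently small $\eps$ is $Q+1$. For $\mathbb H^3$ these dimensions are $9$ and $5$.
\end{corollary}

The construction does not use dilations, so it also applies to discrete groups. For their balls, counting points does not exclude the target $\R^Q$, and a different obstruction is needed.

\begin{theorem}\label{balls}
Let $\Gamma$ be a finitely generated group of polynomial growth of degree $Q$ that is not virtually abelian, and let $\Gamma_R$ be the ball of radius $R\ge2$ in a word metric $d_\Gamma$.
\begin{enumerate}
\item Theorem \ref{main} holds with $(\Gamma,d_\Gamma)$ in place of $(G,d_G)$. In particular, $c_{Q+1}(\Gamma_R,d_\Gamma)\lesssim_\Gamma\sqrt{\log R}$.
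\item $c_Q(\Gamma_R,d_\Gamma)\gtrsim_\Gamma(\log R)^{\frac12+\frac1{2Q+5}}$.
\end{enumerate}
\end{theorem}

The Hilbertian distortion of $\Gamma_R$ has order $\sqrt{\log R}$ \cite{Ryoo2}. Thus $Q+1$ is exactly the first dimension in which this order is attained.

These problems go back to Assouad \cite{Assouad}, who embedded the snowflakes of any doubling metric space with distortion $O(\eps^{-1/2})$ in a dimension that grows as $\eps\to0$. Naor and Neiman \cite{NN} made the dimension proportional to the logarithm of the doubling constant, with a larger power of $1/\eps$ in the distortion. Their question whether the larger distortion is unavoidable for $\mathbb H^3$ led to \cite{Tao,Ryoo}. See Naor and Ren \cite{NR} for recent work on the order of magnitude of the dimension. In the abelian case, David and Toro \cite{DT} embedded the snowflakes of $\R^n$ with small $\eps$ into $\R^{n+1}$.

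We do not determine how the constant in Theorem \ref{main} grows as $\eps_0$ approaches $1-Q/D$. Proposition \ref{threshold} gives only a lower bound.

\begin{question}
Is $c_D(G,d_G^{1-\eps})$ of order $(1-Q/D-\eps)^{-1}$ as $\eps\uparrow1-Q/D$?
\end{question}

Let us describe the proof. Put $\theta=1-\eps$ and $n=\dim G$. In \cite{Tao,Ryoo} the embedding is a lacunary sum, and a Nash--Moser scheme makes the horizontal derivatives of each summand orthogonal to those of the sum of the coarser ones. This requires many derivatives to be linearly independent, which costs dimensions. We keep Tao's principle that the \emph{square} of the horizontal derivative should grow by a bounded amount at each scale. However, we work with embeddings of $G\times(-1,1)^{D-n}$ onto open subsets of $\R^D$, which we call tubes, and we place each tube inside the previous one.

In passing from scale $r$ to scale $r/A$, the directions in $V_j$ must be lengthened by the factor $A^{j-\theta}$. This multiplies $n$-dimensional volume by $A^{Q-n\theta}$. Meanwhile the volume of the cross-section is divided by $A^{(D-n)\theta}$. So there is room to spare precisely when $D\theta>Q$. In Section \ref{sec:fold} we fold a long thin tube into a short thick one while wasting a factor in volume that does not depend on $A$. Folding spoils the bi-Lipschitz constant of the tube by a bounded factor. In Section \ref{sec:nash} we restore this constant by adding a large standard metric, using the twists of Nash \cite{Nash}. For small $\eps$ neither operation moves the horizontal coordinates, so the square of the horizontal derivative grows only additively. Exact orthogonality is never needed.

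Nested tubes are a familiar way of building snowflake curves (see for instance \cite{RV}), and Le Donne \cite{LD} applied Nash's method to Riemannian approximations of sub-Riemannian manifolds to obtain path isometries. What we add is the economical folding and a class of tubes whose estimates do not depend on the size of the horizontal derivative.

Section \ref{sec:prelim} sets up this class. After the two operations have been constructed, Section \ref{sec:iter} combines them into one step, which is iterated in Section \ref{sec:embed}. The lower bounds are proved in Section \ref{sec:sharp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hierarchy of constants}
The constants are chosen in three stages.
\begin{itemize}
\item The constants $m,p,C_1,C_2,C_3,K_0,K_1,K_2,\sigma$ depend only on the dimensions $n$ and $D$.
\item The ratio $A$ of consecutive scales is large in terms of these constants, $Q$ and $\eps_0$.
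\item The flatness parameter $\tau$ is small in terms of all the above.
\end{itemize}
None of them depends on $\eps$ or on the parameter $\Lambda$ introduced below. Up to the end of Section \ref{sec:fold}, implicit constants depend only on $n$ and $D$ unless otherwise indicated.

\subsection{Some nilpotent group geometry}
From now on $G$ is a simply connected nilpotent Lie group of dimension $n$ and step $s$. We identify $\g$ with the left-invariant vector fields. Fix a basis $X_1,\dots,X_n$ of $\g$ and weights $w_i\in\{1,\dots,s\}$ such that the $X_i$ with $w_i\ge j$ span the $j$th term of the lower central series. Set
\[
Q=\sum_iw_i,\qquad \Big\|\exp\Big(\sum_ix_iX_i\Big)\Big\|=\max_i|x_i|^{1/w_i}.
\]
If $G$ is nonabelian, then $Q\ge n+1$. We treat two cases together.
\begin{itemize}
\item[(C)] $G$ is a Carnot group, $X_i\in V_{w_i}$ and $d=d_G$. Then $d(x,y)\asymp_G\|x^{-1}y\|$ by homogeneity.
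\item[(R)] $d$ is a left-invariant Riemannian distance. Then $1+d(x,y)\asymp_G1+\|x^{-1}y\|$ by \cite{Gui}.
\end{itemize}

A \emph{frame} is a basis $Y=(t_1X_1,\dots,t_nX_n)$ with all $t_i>0$. Declaring it orthonormal defines a norm $|Z|$ on $\g$ and a left-invariant Riemannian distance $d_Y$. Its closed balls are denoted by $B_Y(x,t)$. For open $\Omega\subset G$ we write $\Omega^t=\{x:B_Y(x,t)\subset\Omega\}$.

A frame is \emph{$\tau$-flat} if its structure constants are at most $\tau$ in absolute value. We scale the $X_i$ so that they form a $1$-flat frame. The bracket $[X_i,X_j]$ involves only weights at least $w_i+w_j$, and only this weight in case (C). Hence
\begin{equation}\label{flat}
(\tau r^{w_i}X_i)_{i=1}^n\text{ is $\tau$-flat for all $r>0$ in case (C), and for all $r\ge1$ in case (R).}
\end{equation}

In the exponential coordinates of a $\tau$-flat frame, $\tau\le1$, the product and the fields $Y_i$ are polynomial of bounded degree. By the Baker--Campbell--Hausdorff formula, their coefficients are within $O(\tau)$ of those for the group $\R^n$. Local estimates are therefore uniform over all $1$-flat frames. In particular, for such frames,
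\begin{equation}\label{log}
d_Y(e,\exp Z)\le|Z|,\qquad\text{and}\qquad |Z|\lesssim_td_Y(e,\exp Z)\quad\text{if }d_Y(e,\exp Z)\le t .
\end{equation}
The second inequality follows by integrating the equations of a unit speed curve in order of increasing weight.

A \emph{derivative of order $j$} will mean an operator $Z_1\cdots Z_j$, where the $Z_l$ are left-invariant fields of unit length. The next lemma is Assouad's coloring argument, as used in \cite[Proposition 5.1]{Ryoo}.

\begin{lemma}\label{immersion}
There are constants $m$ and $C_1$ such that for every $1$-flat frame there is a smooth map $\xi:G\to\R^m$ whose derivatives of order $j$ are $O_j(1)$ and which satisfies $2|Z|^2\le|Z\xi|^2\le C_1^2|Z|^2$ for all $Z\in\g$.
\end{lemma}

\begin{proof}
Multiply $\log:G\to\g\cong\R^n$ by a fixed smooth cutoff in $|\log x|$ that equals $1$ near $B_Y(e,1)$. By \eqref{log} the product can be taken to have support in $B_Y(e,t)$, with $t=O(1)$. Volume comparison and greedy coloring split a maximal $1$-separated subset of $G$ into $O(1)$ classes, each $3t$-separated. For each class, add up the left translates of the cut-off map to the points of the class. Concatenate these sums and multiply by a large constant.
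\end{proof}

We fix $p=m+3$ and $K_0=(C_1^2+2)^{1/2}\ge2$.

\subsection{Tubes}
Let $k=D-n$, and assume $k\ge2$. We extend each frame to the nilpotent group $G\times\R^k$ by the coordinate fields $\partial_{u_1},\dots,\partial_{u_k}$, and keep the notation above. Put $I_t=(-t,t)^k$.

Throughout, $H$ is either the empty set or $\{i:w_i=1\}$. We write $|Z|_H$ for the Euclidean norm of the coordinates of $Z$ indexed by $H$. These coordinates vanish on brackets, so they are unchanged by $\Ad$.

Let $K\ge1$, $\Lambda\ge0$ and $2\le j\le p$. A \emph{$(K,\Lambda)$-tube of order $j$} for the frame $Y$ is a smooth injective map $E$ from an open set $U\subset G\times\R^k$ to $\R^D$ whose derivatives of orders $2,\dots,j$ are bounded by $K$, and which satisfies
\begin{equation}\label{tube}
K^{-2}|Z|^2\le|ZE|^2\le\Lambda|Z|_H^2+K^2|Z|^2,\qquad Z\in\g\oplus\R^k .
\end{equation}
Its \emph{core} is $E(\cdot,0)$. Eventually $\Lambda$ will be $O(1/\eps)$. Our operations may increase $K$, but they must not multiply $\Lambda$ by a constant.

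\begin{lemma}\label{lift}
\begin{enumerate}
\item Let $E$ be a $(K,\Lambda)$-tube on $U$, and let $B_Y(z,t)\subset U$. Then $E(B_Y(z,t))$ contains the open ball of radius $t/K$ about $E(z)$, and
\[
|E(z)-E(z')|\ge K^{-1}\min\{t,d_Y(z,z')\},\qquad z'\in U.
\]
\item Let $0<|Z|\le K^{-2}$. If a smooth map $E$ satisfies $|ZE|\ge|Z|/K$ and $|ZZE|\le K|Z|^2$ along the curve $z\exp(tZ)$, $0\le t\le1$, then $E(z\exp Z)\ne E(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $E$ is a local diffeomorphism. Lift a segment of length $\ell<t/K$ issuing from $E(z)$, starting at $z$. The lift has length at most $K\ell$, so it stays in the compact set $B_Y(z,t)$ and continues to the end of the segment. Both claims follow, the second by injectivity. Part (2) is Taylor's formula.
\end{proof}

Let $Y'$ be a frame with $Y'_i=Y_i$ for $i\in H$. Let $S$ be a smooth injective map between open subsets of $G\times\R^k$, and let $J$ be the matrix of $dS$, with the frame $Y'$ in the source and $Y$ in the target. We call $S$ \emph{$C$-regular from $Y'$ to $Y$} if
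\begin{itemize}
\item $J$, $J^{-1}$ and the $Y'$-derivatives of $J$ of order at most $p-1$ are bounded by $C$;
\item the rows of $J$ indexed by $H$ are those of the identity matrix.
\end{itemize}

\begin{lemma}\label{compose}
If $E$ is a $(K,\Lambda)$-tube of order $j$ for $Y$ and $S$ is $C$-regular from $Y'$ to $Y$, then $E\circ S$ is an $(O_{K,C}(1),\Lambda)$-tube of order $j$ for $Y'$.
\end{lemma}

\begin{proof}
Since $|JZ|_H=|Z|_H$, the bounds \eqref{tube} persist with the same $\Lambda$. Now differentiate the identity $Y'_a(E\circ S)=\sum_bJ_{ba}\,(Y_bE)\circ S$. A first derivative $Y_bE$ survives only when multiplied by a derivative of $J_{ba}$. That factor vanishes if $b\in H$, and $|Y_bE|\le K$ if $b\notin H$. All other terms are bounded.
\end{proof}

\subsection{Smoothing}
As in \cite{Tao}, lost derivatives are recovered by mollification.

\begin{lemma}\label{smooth}
Let $E$ be a $(K,\Lambda)$-tube of order $2$ on $\Omega\times I_1$ for a $1$-flat frame. There is an $(O_K(1),\Lambda)$-tube $\widetilde E$ of order $p$ on $\Omega^1\times I_{1/2}$ with $|\widetilde E-E|\le1/(8K)$.
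\end{lemma}

\begin{proof}
Let $\delta$ be small in terms of $K$. Let $\varphi$ be an even smooth probability density on $\g\oplus\R^k\cong\R^D$, supported in $\{|W|\le\delta\}$. On $\Omega^{1/2}\times I_{3/4}$ define
\[
\widetilde E(z)=\int E(z\exp W)\varphi(W)\,dW .
\]
The linear Taylor term integrates to zero, so $|\widetilde E-E|\le K\delta^2$. With $Z^W=\Ad_{\exp(-W)}Z$ we have
\[
Z\widetilde E(z)=\int(Z^WE)(z\exp W)\varphi(W)\,dW,\qquad |Z^W-Z|\lesssim\delta|Z|,\qquad|Z^W-Z|_H=0 .
\]
Jensen's inequality gives $|Z\widetilde E|^2\le\Lambda|Z|_H^2+4K^2|Z|^2$. Applying \eqref{tube} to $Z^W-Z$ and using the bound on second derivatives, we get $|Z\widetilde E-ZE|\lesssim K\delta|Z|$. Thus $|Z\widetilde E|\ge|Z|/(2K)$.

Likewise $Z_1Z_2\widetilde E$ is an average of values of $Z_1^WZ_2^WE$, so the second derivatives of $\widetilde E$ are at most $4K$. They are finite sums of convolutions of bounded functions with smooth kernels. Further derivatives can be placed on the kernels and are $O_{K,\delta}(1)$.

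Finally, suppose that $\widetilde E(z)=\widetilde E(z')$ with $z,z'\in\Omega^1\times I_{1/2}$. Then $|E(z)-E(z')|\le2K\delta^2$. By Lemma \ref{lift}(1) and \eqref{log}, $z'=z\exp Z$ with $|Z|\lesssim K^2\delta^2$. Lemma \ref{lift}(2), with the constant $4K$, gives $z=z'$.
\end{proof}

\section{Nash twists for tubes}\label{sec:nash}

In this section the frame is $1$-flat, $Z$ denotes an element of $\g$, and $v$ an element of $\R^k$. We first replace a tube by a normal neighborhood of its core.

\begin{lemma}\label{straight}
Let $E$ be a $(K,\Lambda)$-tube of order $j\ge3$ on $\Omega\times I_{1/K}$, with core $F$. There are $K'=K'(K)$ and linear isometries $\nu(x):\R^k\to\R^D$ such that $E^\flat(x,u)=F(x)+\nu(x)u$ is a $(K',\Lambda)$-tube of order $j-1$ on $\Omega^1\times I_{1/K'}$, and
\begin{equation}\label{pyth}
\Big||(Z+v)E^\flat(x,u)|^2-|ZF(x)|^2-|v|^2\Big|\le K'|u|\,(|Z|^2+|v|^2).
\end{equation}
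\end{lemma}

\begin{proof}
Let $M(x)$ be the linear map $Z\mapsto ZF(x)$, and let $P(x)$ be the orthogonal projection onto the orthogonal complement of its range. Although $M$ may be large, the derivatives of $P$ of order at most $j-1$ are $O_K(1)$. To see this at a point $x_0$, put $T=(M(x_0)^*M(x_0))^{-1/2}$, which has norm at most $K$. The map $M(x)T$ has the same range as $M(x)$ and is an isometry at $x_0$. Its derivatives of orders $1,\dots,j-1$ are $O_K(1)$. The claim follows because the projection is a smooth function of the matrix near the compact set of isometries.

Put $N(x)v=P(x)\,(vE)(x,0)$. Since $|N(x)v|=\min_Z|(Z+v)E(x,0)|$, we have $|v|/K\le|Nv|\le K|v|$. Hence $\nu=N(N^*N)^{-1/2}$ is an isometry onto the normal space, and its derivatives of order at most $j-1$ are $O_K(1)$. This bounds the derivatives of $E^\flat$ of orders $2,\dots,j-1$.

We have $(Z+v)E^\flat=ZF+\nu v+(Z\nu)u$. Differentiating $ZF\cdot\nu u=0$ gives
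\[
ZF\cdot(Z\nu)u=-ZZF\cdot\nu u,
\]
which is at most $K|Z|^2|u|$ in absolute value. This proves \eqref{pyth} for $|u|\le1$, and hence \eqref{tube} for small $|u|$, with constants depending only on $K$.

Suppose that $E^\flat(x,u)=E^\flat(x',u')$ with $x,x'\in\Omega^1$ and $|u|,|u'|\le\delta$. Then $|F(x)-F(x')|\le2\delta$, so $d_Y(x,x')\le2K\delta$ by Lemma \ref{lift}(1) if $\delta$ is small. For $\delta$ small enough in terms of $K$, Lemma \ref{lift}(2) shows that the two points coincide.
\end{proof}

The next proposition makes the metric of a tube, apart from the term containing $\Lambda$, comparable to a multiple of the standard one in the directions of $G$. The constant of comparison is $K_0$, whatever the initial constant $K$.

\begin{proposition}\label{nash}
For every $K\ge1$ there is $\sigma=\sigma(K)\in(0,1)$ with the following property. If $E$ is a $(K,\Lambda)$-tube of order $p$ on $\Omega\times I_1$, then there is a $(1/\sigma,\Lambda)$-tube $E^\sharp$ of order $2$ on $\Omega^{m+1}\times I_\sigma$ such that $|E^\sharp(x,u)-E(x,0)|\le2$ and
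\begin{equation}\label{reset}
K^2|Z|^2+\tfrac12|v|^2\le|(Z+v)E^\sharp|^2\le\Lambda|Z|_H^2+K_0^2K^2|Z|^2+2|v|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\xi=(\xi_1,\dots,\xi_m)$ be given by Lemma \ref{immersion}. Starting from $E_0=E$, define for $j=1,\dots,m$
\[
E_j(x,u)=E_{j-1}^\flat\big(x,u+\gamma_j(x)\big),\qquad\gamma_j=\frac K{\lambda_j}\big(\cos\lambda_j\xi_j,\ \sin\lambda_j\xi_j,\ 0,\dots,0\big).
\]
Here $\lambda_j$ is large in terms of $K,\lambda_1,\dots,\lambda_{j-1}$. The map $(x,u)\mapsto(x,u+\gamma_j(x))$ is $O_{K,\lambda_j}(1)$-regular. By Lemmas \ref{straight} and \ref{compose}, $E_j$ is therefore an $(O_K(1),\Lambda)$-tube of order $p-j$ on $\Omega^j\times I_t$, for some $t\gtrsim_K1$.

Let $F_j$ be its core. We have $|\gamma_j|=K/\lambda_j$ and $|Z\gamma_j|=K|Z\xi_j|$. By \eqref{pyth} with $u=\gamma_j$ and $v=Z\gamma_j$, we can choose $\lambda_j$ so that
\[
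\big||ZF_j|^2-|ZF_{j-1}|^2-K^2|Z\xi_j|^2\big|\le\frac{|Z|^2}{2m},\qquad|F_j-F_{j-1}|\le\frac1m .
\]
Let $E^\sharp=E_m^\flat$, which has order $p-m-1=2$. Sum over $j$ and apply \eqref{pyth} once more. If $\sigma$ is small, then for $u\in I_\sigma$ we get $|E^\sharp(x,u)-F_0(x)|\le2$ and
\[
\big||(Z+v)E^\sharp|^2-|ZF_0|^2-K^2|Z\xi|^2-|v|^2\big|\le|Z|^2+\tfrac12|v|^2 .
\]
Now \eqref{reset} follows from Lemma \ref{immersion} and $0\le|ZF_0|^2\le\Lambda|Z|_H^2+K^2|Z|^2$.
\end{proof}

\section{Folding with bounded loss of volume}\label{sec:fold}

We now lengthen one direction of $G$ by a factor $a$, at the cost of a factor $O(a)$ in the thickness of one normal direction. The other normal coordinates are left unchanged and are omitted from the notation.

\begin{proposition}\label{fold}
There is a constant $C_2\ge1$, depending only on $n$ and $D$, such that for every $b_*\ge1$ the following holds for some $\tau_*>0$. Let $Y$ be $\tau_*$-flat, let $i\notin H$, and let $1\le a\le b\le b_*$. Let $Y'$ be obtained from $Y$ by replacing $Y_i$ with $Y_i/a$. Then there is a map
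\[
S:G\times\Big(-\frac b{C_2a},\frac b{C_2a}\Big)\to G\times(-b,b)
\]
that is $C_2$-regular from $Y'$ to $Y$ and moves the $G$-coordinate by at most $C_2b$ in $d_Y$.
\end{proposition}

Write $V=Y_i$, and call the curves $t\mapsto x\exp(tV)$ \emph{lines}. We shall wind each line into a row of double spirals. The positions of the spirals must vary slowly from line to line. We cannot simply space them periodically, because the one-form dual to $V$ need not be closed. Instead we use a marker construction of the kind common in dynamics.

Write elements of $\g$ as $y+tV$, with $y$ in the span of the other $Y_l$. For $q\in G$, the chart $\psi_q(y,t)=q\exp(y)\exp(tV)$ is a diffeomorphism onto $G$, since it is triangular in exponential coordinates centered at $q$. In this chart $V=\partial_t$. Put $T=37^n$.

\begin{lemma}\label{markers}
Let $R\ge1$, and let $Y$ be $\tau$-flat with $\tau$ small in terms of $R$. There is a set $\mathcal P\subset G$ such that
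\begin{enumerate}
\item the sets $\Pi_q=\psi_q(\{|y|\le2R,\ |t|\le2\})$, $q\in\mathcal P$, are disjoint and form a locally finite family;
\item for each $x\in G$ there are $q\in\mathcal P$, $|t|\le2T$ and $|y|\le R$ with $x\exp(tV)=\psi_q(y,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the symmetric subsets $W_1=\{|y|<5R,\ |t|<5\}$ and $W_2=\{|y|<R/2,\ |t|<T\}$ of $\g$. Let $\mathcal P$ be maximal subject to $q^{-1}q'\notin\exp(W_1\cup W_2)$ for distinct $q,q'\in\mathcal P$. All products below involve elements of size $O(R)$, so in exponential coordinates they agree with sums up to errors that tend to $0$ with $\tau$. The exclusion of $W_1$ gives (1).

By maximality, each point $x\exp(tV)$ with $|t|\le T/4$ lies in $q\exp(W_1\cup W_2)$ for some $q\in\mathcal P$. If one of them lies in some $q\exp W_2$, then (2) holds for this $q$. Otherwise the segment is covered by sets $q\exp W_1$. Each of these meets it within an interval of length $11$, so at least $T/22$ of them meet it. The corresponding points $\log(x^{-1}q)$ satisfy $|y|\le6R$ and $|t|\le T/4+6$. By the exclusion of $W_2$, their $y$-coordinates are $R/3$-separated. So there are at most $37^{n-1}<T/22$ of them, a contradiction.
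\end{proof}

\begin{proof}[Proof of Proposition \ref{fold}]
Replace $Y$ by $bY$ and $u$ by $u/b$. It then suffices, for $1\le a\le b_*$ and a sufficiently flat frame, to construct an injective map
\[
S:G\times(-\kappa/a,\kappa/a)\to G\times(-1,1),\qquad\kappa\asymp1,
\]
with displacement $O(1)$, whose matrix $J$ has the required rows indexed by $H$ and satisfies
\begin{equation}\label{goal}
|J^{-1}|\lesssim1,\qquad\text{the $Y'$-derivatives of $J$ of order $j$ are $O(a^j)$ for $0\le j<p$.}
\end{equation}
Indeed, scaling back divides derivatives of order $j$ by $b^j\ge a^j$. Let $R$ be large in terms of $b_*$, and take $\mathcal P$ from Lemma \ref{markers}.

\smallskip\noindent\emph{Step 1: the spirals.}
Fix a smooth even function $\chi:\R\to[0,1]$ that equals $1$ on $[-\frac13,\frac13]$ and vanishes outside $(-\frac23,\frac23)$. Define smooth functions on $G$ by
\[
\vartheta=a\,\chi(|y|/3R)\,\chi(t),\qquad h=t(e^{\I\vartheta}-1),\qquad\eta=t\,\partial_t\vartheta
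\]
at the point $\psi_q(y,t)\in\Pi_q$, and by $0$ outside the sets $\Pi_q$.

Restrict them to a line, which we identify with the real axis of $\mathbb C$, and put $\gamma(t)=t+h(t)$. Each $\Pi_q$ met by the line determines a unit disc, centered at the point where the $t$-coordinate of $\psi_q$ vanishes. These discs are disjoint. The curve $\gamma$ is the image of the real axis under the diffeomorphism of $\mathbb C$ that rotates the circle of radius $r$ in each disc through the angle $a\chi(|y|/3R)\chi(r)$ and fixes all other points. The inverse of this diffeomorphism is $O(a)$-Lipschitz.

We have $\gamma'=e^{\I\vartheta}(1+\I\eta)$. Let $\mu=\sqrt{1+\eta^2}$ be the speed and $\zeta=\gamma'/\mu$ the unit tangent. Then
\begin{equation}\label{speed}
1\le\mu\lesssim a,\qquad|\zeta^{(j)}|+|(1/\mu)^{(j)}|\lesssim_ja^j,\qquad\int_{t-3T}^{t+3T}\mu\gtrsim a .
\end{equation}
The first two estimates hold because $\vartheta$, $\eta$ and their derivatives of each fixed order are $O(a)$, while $1/\mu$ and $\eta/\mu$ have bounded derivatives as functions of $\eta$. For the third, Lemma \ref{markers}(2) provides a disc with $|y|\le R$, and on its diameter $\int|\eta|\gtrsim a$.

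\smallskip\noindent\emph{Step 2: thickening.}
We claim that for a small constant $\kappa$ the map
\[
\Theta(t,u)=\gamma(t)+\I u\zeta(t),\qquad|u|<\kappa/a,
\]
is injective. Suppose that $\Theta(t,u)=\Theta(t',u')$ with $t<t'$. Then $|\gamma(t)-\gamma(t')|\le2\kappa/a$, so $t'-t=O(\kappa)\le\frac13$ by the Lipschitz bound.

In fact $t'-t\le|\gamma(t)-\gamma(t')|$. If neither point is within $\frac23$ of the center of a disc, then both are fixed by $\gamma$. Otherwise they lie in one disc. If they are on the same side of its center, the inequality holds because distances to the center are preserved. If they are on opposite sides, both lie in the concentric disc of radius $\frac13$, which is rotated rigidly.

Thus $t'-t\le2\kappa/a$, and $\zeta$ varies by $O(\kappa)$ on $[t,t']$. Since $\I\zeta'$ is a real multiple of $\zeta$, the derivative $\partial_t\Theta=(\mu+O(\kappa))\zeta$ is a positive multiple of $\zeta$. Hence $\Theta(t',u')-\Theta(t,u')$ has positive inner product with $\zeta(t)$. But this vector equals $\Theta(t,u)-\Theta(t,u')$, which is orthogonal to $\zeta(t)$. This contradiction proves the claim, the case $t=t'$ being trivial. Note also that $|\operatorname{Im}\Theta|\le\frac23+\kappa<1$.

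\smallskip\noindent\emph{Step 3: equalizing the speed.}
Put $\rho(t)=\chi(t/9T)$, $\bar\mu=\mu*\rho$ and $\omega=(1/\bar\mu)*\rho$, with convolution along the line. By \eqref{speed}, $\bar\mu\asymp a$, $a\omega\asymp1$ and $|a\omega^{(j)}|\lesssim_j1$. Define
\[
g(t)=\int_\R\Big(\frac1{\bar\mu(t')}\int_{-\infty}^t\mu(t'')\rho(t''-t')\,dt''-\mathbf 1_{\{t'<t\}}\Big)dt' .
\]
The integrand lies in $[-1,1]$ and vanishes for $|t'-t|>6T$. So $|g|\le12T$, and differentiation gives $1+g'=\mu\omega>0$. Let $\phi$ be the inverse of $t\mapsto t+g(t)$, and write
\[
\Theta(\phi(t),u)-t=\alpha+\I\beta .
\]
This construction does not depend on the choice of origin on the line. It therefore defines smooth bounded real functions $\alpha,\beta$ of $(x,u)$. Set
\[
S(x,u)=\big(x\exp(\alpha(x,u)V),\ \beta(x,u)\big).
\]
This map preserves the product of each line with the $u$-axis, so it is injective by Step 2.

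The $2\times2$ block of $J$ corresponding to that plane has the columns
\begin{equation}\label{block}
\frac{\zeta+\I u\zeta'/\mu}{a\omega}\circ\phi\qquad\text{and}\qquad\I\zeta\circ\phi .
\end{equation}
They are orthogonal and have length $\asymp1$. For a function $f$ on the line, $(V/a)(f\circ\phi)=\big(f'/(a\omega\mu)\big)\circ\phi$. By \eqref{speed} and $|u|<\kappa/a$, applying $j$ of the operators $V/a$ and $\partial_u$ to \eqref{block} therefore gives $O(a^j)$.

\smallskip\noindent\emph{Step 4: the other directions.}
For $l\ne i$,
\begin{equation}\label{transverse}
dS(Y_l)=\Ad_{\exp(-\alpha V)}Y_l+(Y_l\alpha)V+(Y_l\beta)\partial_u .
\end{equation}
Since $i\notin H$, the rows of $J$ indexed by $H$ are those of the identity.

Let $o(1)$ denote a quantity that tends to $0$ with the flatness parameter when $R$ and $b_*$ are fixed. Fix $x\in G$ and work in the chart $\psi_x$, on $\{|y|\le1,\ |t|\le100T\}$. There $Y_l=\partial_{y_l}+o(1)$. For each $\Pi_q$ meeting this region, $\psi_q^{-1}\circ\psi_x$ is a translation up to $o(1)$. Both statements hold in $C^{p+1}$, uniformly in $x$.

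Call a function \emph{slow} if its partial derivatives of order at most $p$ are $O_{b_*}(1)$, and those involving $y$ are $O_{b_*}(1/R)+o(1)$. By their definitions, $\vartheta$, $h$ and $\eta$ are slow. The functions $\alpha$ and $\beta$ are obtained from these by smooth compositions, by integration in $t$ over windows of length $O(T)$, and by inverting $t+g$, whose $t$-derivative is $\gtrsim1/b_*$. The chain rule shows that each operation preserves slowness. So $\alpha$, $\beta$ are slow near $t=0$.

Now take $R$ large and then the frame sufficiently flat. By \eqref{transverse}, $J$ differs arbitrarily little in $C^{p-1}$ from the direct sum of the identity and the block \eqref{block}. Every derivative of that block of order at most $p-1$ that involves some $Y_l$, $l\ne i$, is also arbitrarily small. Together with Step 3, this gives \eqref{goal} with constants independent of $b_*$.
\end{proof}

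\section{Main iteration lemma}\label{sec:iter}

Fix $\theta_0=1-\eps_0>Q/D$. Let $K_1$ be the constant of the tube produced by Lemma \ref{smooth} when $K=K_0$. By Lemma \ref{compose} there is $K_2\ge1$ such that composing a $(K_1,\Lambda)$-tube of order $p$ with at most $nk$ maps, each $C_2$-regular, gives a $(K_2,\Lambda)$-tube of order $p$. Let $\sigma=\sigma(K_2)$ be as in Proposition \ref{nash}, and put $C_3=nkC_2+m+2$. Choose $A>2K_2$ so large that
\begin{equation}\label{A}
\sigma A^{\theta_0}>16K_0,\qquad\tfrac12\sigma C_2^{-n}A^{(D\theta_0-Q)/k}\ge1 .
\end{equation}
Given $\theta\in[\theta_0,1)$, set
\[
H=\{i:A^{w_i-\theta}\le K_2\}.
\]
Since $A>K_2$, this set is either empty or equal to $\{i:w_i=1\}$.

\begin{lemma}[main iteration lemma]\label{step}
The following holds for all sufficiently small $\tau>0$, uniformly in $\theta\in[\theta_0,1)$ and $\Lambda\ge0$. Let $E$ be a $(K_0,\Lambda)$-tube of order $2$ on $\Omega\times I_1$ for a $\tau$-flat frame $Y$. Then there is a $(K_0,\Lambda^+)$-tube $E^+$ of order $2$ on $\Omega^{C_3}\times I_1$ for the frame $Y^+=(A^{-w_i}Y_i)_i$, where
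\begin{equation}\label{Lambda}
\Lambda^+=A^{-2(1-\theta)}(\Lambda+K_0^2K_2^2),
\end{equation}
such that
\begin{equation}\label{nested}
A^{-\theta}E^+(x,u)\in E\big(B_Y(x,C_3)\times[-\tfrac34,\tfrac34]^k\big),\qquad(x,u)\in\Omega^{C_3}\times I_1 .
\end{equation}
Here and in the proof, $\Omega^t$ refers to the frame $Y$.
\end{lemma}

\begin{proof}
Put $b=\sigma A^\theta\in(16K_0,A]$. The frames to which we apply Propositions \ref{nash} and \ref{fold} arise by multiplying each $Y_i$ by a number in $[A^{-s-1},1]$. They are therefore $A^{s+1}\tau$-flat. We choose $\tau$ so that they are $1$-flat and Proposition \ref{fold} applies to them with $b_*=A$.

\smallskip\noindent\emph{Smoothing.}
Take $\widetilde E$ from Lemma \ref{smooth}. Then $E_1(x,u)=b\widetilde E(x,u/b)$ is a $(K_1,\Lambda)$-tube of order $p$ on $\Omega^1\times I_{b/2}$ for the frame $Y/b$.

\smallskip\noindent\emph{Folding.}
Let $a_i=A^{w_i-\theta}/K_2>1$ for $i\notin H$, and $a_i=1$ for $i\in H$. Then $\prod_ia_i\le A^{Q-n\theta}$. For each $i\notin H$ and each of the $k$ normal coordinates in turn, precompose with the map of Proposition \ref{fold}. We use $a=a_i^{1/k}$, the current frame, and the current half-width of that coordinate. At the end, every half-width is at least
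\[
\frac b2\,C_2^{-n}A^{-(Q-n\theta)/k}=\tfrac12\sigma C_2^{-n}A^{(D\theta-Q)/k}\ge1
\]
by \eqref{A}. In particular the current half-width is at least $a$ at each fold, as the proposition requires.

Each fold moves the $G$-coordinate by at most $C_2$ in $d_Y$, because the distance of its target frame is at least $b\,d_Y$. We thus obtain a $(K_2,\Lambda)$-tube $E_2$ of order $p$ on $\Omega^{1+nkC_2}\times I_1$ for the frame $Y'=(Y_i/(ba_i))_i$. Moreover,
\begin{equation}\label{core}
E_2(x,0)=b\widetilde E(z)\quad\text{for some }z\in B_Y(x,nkC_2)\times I_{1/2}.
\end{equation}

\smallskip\noindent\emph{Twisting and rescaling.}
Apply Proposition \ref{nash} to $E_2$, and set $E^+(x,u)=\sigma^{-1}E_2^\sharp(x,\sigma u)$. Since $d_{Y'}\ge d_Y$, this injective map is defined on $\Omega^{C_3}\times I_1$. We have $Y_i^+=\sigma t_iY_i'$, where
\[
t_i=1/K_2\quad(i\notin H),\qquad t_i=A^{\theta-1}\in[1/K_2,1]\quad(i\in H).
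\]
So the second derivatives of $E^+$ in the frame $Y^+$ are at most $\sigma^{-1}\sigma^2\sigma^{-1}=1$. For $Z=\sum z_iY_i^+$ and $v\in\R^k$, the vector $(Z+v)E^+$ is a value of $(\sum t_iz_iY_i'+v)E_2^\sharp$. Hence \eqref{reset} gives
\[
\sum_iz_i^2+\tfrac12|v|^2\le|(Z+v)E^+|^2\le\Lambda^+\sum_{i\in H}z_i^2+K_0^2\sum_{i\notin H}z_i^2+2|v|^2 .
\]
Thus $E^+$ is a $(K_0,\Lambda^+)$-tube of order $2$.

Finally, with $z$ as in \eqref{core},
\[
|A^{-\theta}E^+(x,u)-E(z)|=|b^{-1}E_2^\sharp(x,\sigma u)-E(z)|\le\frac2b+\frac1{8K_0}<\frac1{4K_0}.
\]
Lemma \ref{lift}(1) with $t=\frac14$ gives \eqref{nested}.
\end{proof}

\section{Construction of the embedding}\label{sec:embed}

Implicit constants may now depend on $G$, $D$ and $\eps_0$, and hence on $A$ and $\tau$. Let $0<\eps\le\eps_0$ and $\theta=1-\eps$. We take for $\Lambda$ the fixed point of \eqref{Lambda}:
\[
\Lambda=\frac{K_0^2K_2^2}{A^{2\eps}-1}\lesssim\frac1\eps .
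\]

\begin{proposition}\label{embed}
In case (C) there is a map $f:G\to\R^D$ with
\begin{equation}\label{bilip}
d(x,y)^\theta\lesssim|f(x)-f(y)|\lesssim\eps^{-1/2}d(x,y)^\theta
\end{equation}
for all $x,y\in G$. In case (R) there is a map that satisfies \eqref{bilip} when $d(x,y)$ exceeds a constant independent of $\eps$, and $|f(x)-f(y)|\lesssim\eps^{-1/2}$ otherwise.
\end{proposition}

\begin{proof}
Fix an integer $M\ge1$. Let $M'=2M$ in case (C) and $M'=M$ in case (R). For $0\le j\le M'$ put $r_j=A^{M-j}$. The frame $Y^j=(\tau r_j^{w_i}X_i)_i$ is $\tau$-flat by \eqref{flat}. Denote its distance by $d_j$ and its closed balls by $B_j$. Note that $d_{j+1}\ge Ad_j$.

Let $\Omega_0=\{x:d_0(e,x)<10C_3\}$. Define $E_0(\exp Z,u)=(Z,u)$, using the coordinates of $Y^0$. If $\tau$ is small, $E_0$ is a $(K_0,\Lambda)$-tube of order $2$ on $\Omega_0\times I_1$. Repeated use of Lemma \ref{step} gives $(K_0,\Lambda)$-tubes $E_j$ for $Y^j$ on sets $\Omega_j\times I_1$. Since $\sum_jC_3A^{-j}<2C_3$, every $\Omega_j$ contains $B_0(e,8C_3)$.

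For $x\in B_0(e,1)$ consider the sets
\[
\mathcal T_j(x)=r_j^\theta E_j\big(B_j(x,2C_3)\times[-\tfrac34,\tfrac34]^k\big).
\]
They decrease with $j$, by \eqref{nested} and the inclusion $B_{j+1}(x,2C_3)\subset B_j(x,C_3)$. Choose $f_M(x)\in\mathcal T_{M'}(x)$.

Let $x,y\in B_0(e,1)$, and let $j\le M'$ be the largest index with $d_j(x,y)\le5C_3$. Both $f_M(x)$ and $f_M(y)$ lie in $r_j^\theta E_j(B_j(x,7C_3)\times I_1)$. The upper bound in \eqref{tube} gives
\[
|f_M(x)-f_M(y)|\lesssim\sqrt{\Lambda+1}\;r_j^\theta\lesssim\eps^{-1/2}r_j^\theta .
\]
Suppose now that $j<M'$. Then the balls $B_{j+1}(x,2C_3)$ and $B_{j+1}(y,2C_3)$ are at $d_{j+1}$-distance at least $C_3$. Lemma \ref{lift}(1), applied to $E_{j+1}$ with $t=\frac15$, gives
\[
|f_M(x)-f_M(y)|\ge\frac{r_{j+1}^\theta}{5K_0}\gtrsim r_j^\theta .
\]
In this case $d_j(x,y)\le5C_3<d_{j+1}(x,y)$, so $\|x^{-1}y\|\asymp r_j$ by \eqref{log}.

As $M\to\infty$, the balls $B_0(e,1)$ exhaust $G$. In case (C), each pair $x\ne y$ has $j<M'$ for all large $M$. In case (R), the equality $j=M'$ forces $r_j=1$ and $d(x,y)\lesssim1$. So the pointwise limit of $f_M-f_M(e)$ along a nonprincipal ultrafilter has the stated properties.
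\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $D\ge Q+1\ge n+2$, this is case (C) of Proposition \ref{embed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balls}(1)]
By the theorems of Gromov \cite{Gro} and Malcev \cite{Mal}, a finite index subgroup of $\Gamma$ is a cocompact lattice in a simply connected nilpotent Lie group $G$. This group is nonabelian, and the degree of growth of $\Gamma$ is $\sum w_i$ \cite{Gui}. Compose a quasi-isometry $\Gamma\to G$ with the map from case (R). The resulting map $F$ satisfies the upper bound in \eqref{bilip} for $d_\Gamma$ and all pairs, and the lower bound when $d_\Gamma(x,y)$ exceeds a constant.

Since $\theta\ge\theta_0$, each half-open unit cube of the integer grid contains $F(x)$ for only $O(1)$ elements $x$. Move these values, within their cube, to distinct points of a fixed sufficiently fine grid. The new map satisfies \eqref{bilip} for all pairs. For the statement on balls take $D=Q+1$ and $\eps=\min\{\eps_0,1/\log R\}$, so that $d_\Gamma^{1-\eps}\asymp d_\Gamma$ on $\Gamma_R$.
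\end{proof}

\section{Sharpness of the dimension}\label{sec:sharp}

\subsection{Snowflakes}
\begin{proof}[Proof of Proposition \ref{threshold}]
Let $\theta=1-\eps$, so that $1/\theta=1+\beta$, and suppose that $d_G(x,x')^\theta\le|f(x)-f(x')|\le Ld_G(x,x')^\theta$. Let $\Sigma$ be the image of the closed unit ball, let $\rho=\operatorname{dist}(\cdot,\Sigma)$, and let $\mathcal V(r)$ be the volume of $\{\rho<r\}$. For $y\in\R^D$ choose $g(y)$ in the unit ball with $|y-f(g(y))|=\rho(y)$.

We claim that if $\rho(y)<r$ and $I$ is the segment from $y$ to $y'=y+16Lre_1$, then
\begin{equation}\label{gaps}
\int_I\rho^\beta\,\mathbf 1_{\{\rho<2r\}}\ge r^{1+\beta}.
\end{equation}
This is clear if $\rho$ reaches $2r$ on $I$, because $\rho$ is $1$-Lipschitz. Otherwise $|f(g(y))-f(g(y'))|\ge12Lr$, so $d_G(g(y),g(y'))\ge(12r)^{1+\beta}$. Fix $0<\delta<r$. Walk along $I$ from $y_0=y$ in steps of length $\ell_i=\max\{\rho(y_i)/2,\delta\}<r$, truncating the last step. Then $d_G(g(y_i),g(y_{i+1}))\le(6\ell_i)^{1+\beta}$. On a step with $\ell_i>\delta$ we have $\rho\ge\ell_i$. The triangle inequality therefore gives
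\[
(12r)^{1+\beta}\le6^{1+\beta}\Big(\int_I\rho^\beta+16Lr\delta^\beta+r^{1+\beta}\Big).
\]
Letting $\delta\to0$ proves \eqref{gaps}.

Integrating \eqref{gaps} over $y\in\{\rho<r\}$ yields $\mathcal V(r)\le16L\int_{\{\rho<2r\}}(\rho/r)^\beta$. Integrating this against $dr/r$ over $[t,Mt]$ yields
\[
\mathcal V(t)\log M\le16L\,2^\beta\beta^{-1}\,\mathcal V(2Mt).
\]
With $\log M=32L2^\beta/\beta$ we get $\mathcal V(t)\le\frac12\mathcal V(2Mt)$. So $\mathcal V(t)=O(t^\gamma)$ as $t\to0$, where $\gamma=\log2/\log(2M)\ge\beta2^{-\beta}/(50L)$. On the other hand, $\Sigma$ contains $\gtrsim t^{-Q/\theta}$ points that are $2t$-separated, so $\mathcal V(t)\gtrsim t^{D-Q/\theta}$. Hence $D-Q/\theta\ge\gamma$.
\end{proof}

\subsection{Balls in the critical dimension}
An embedding with distortion close to $\sqrt{\log R}$ cannot stretch the central direction much at most scales. We show that at each such scale either the image has a hole or the inverse map is far from affine. In $\R^Q$ there is not enough volume for this to happen so often.

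\begin{proof}[Proof of Theorem \ref{balls}(2)]
Constants depend only on $\Gamma$, and $R$ is large. Passing to a finite index subgroup, we may assume that $\Gamma$ is a lattice in a group $G$ of step $s\ge2$. We may also replace $d_\Gamma$ by a distance $d$ as in case (R), scaled so that $\Gamma$ is $1$-separated. Let $f:\Gamma_R\to\R^Q$ satisfy $f(e)=0$ and $d(x,y)\le|f(x)-f(y)|\le Ld(x,y)$. We may assume $L\le\log R$.

\smallskip\noindent\emph{Step 1: scales with little central stretching.}
Take $z\ne e$ in the $s$th term of the lower central series of $\Gamma$, and put $z_j=z^{2^{sj}}$. Then $d(e,z_j)\asymp\|z_j\|\asymp2^j$. For finitely supported $h:\Gamma\to\R^Q$, let $\mathcal E(h)$ be the sum of $|h(x)-h(y)|^2$ over the edges of a fixed Cayley graph. Then
\begin{equation}\label{vertical}
\sum_{j\ge0}4^{-j}\sum_{x\in\Gamma}|h(xz_j)-h(x)|^2\lesssim\mathcal E(h).
\end{equation}
This is a form of the vertical versus horizontal inequalities of \cite{ANT,Ryoo2}; here is a proof. Let $U$ be right translation by $z$ on $\ell^2(\Gamma;\R^Q)$. For $l\ge0$ let $P_l$ be its spectral projection onto $\{e^{\I t}:\pi2^{-s(l+1)}<|t|\le\pi2^{-sl}\}$. As $z$ is central, $P_l$ commutes with all right translations, so $\sum_l\mathcal E(P_lh)\le\mathcal E(h)$. Also
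\[
\|P_lh\|_2^2\lesssim\|(U^{2^{sl}}-1)P_lh\|_2^2\lesssim4^l\mathcal E(P_lh).
\]
The left side of \eqref{vertical} is $\lesssim\sum_{j,l}4^{-j}\min\{1,4^{s(j-l)}\}\|P_lh\|_2^2$. Since $s\ge2$, this is $\lesssim\sum_l4^{-l}\|P_lh\|_2^2$, which proves \eqref{vertical}.

Apply \eqref{vertical} to $h(x)=\min\{1,(2-2d(e,x)/R)_+\}f(x)$, for which $\mathcal E(h)\lesssim L^2R^Q$. Choose $J\asymp\log R$ with $d(e,z_j)\le R/4$ for $j\le J$. The average over $x\in\Gamma_{R/4}$ of $\sum_{j\le J}4^{-j}|f(xz_j)-f(x)|^2$ is then $O(L^2)$. Each term of this sum is $\gtrsim1$, so $L\gtrsim\sqrt J$. By Markov's inequality there is a power of two $M\ge1$, with $M\asymp L/\sqrt J$, such that at least half of the points $x\in\Gamma_{R/4}$ satisfy
\begin{equation}\label{good}
|f(xz_j)-f(x)|\le M2^j\quad\text{for at least $J/4$ indices }j\in[J/2,J].
\end{equation}

\smallskip\noindent\emph{Step 2: each such scale gives a bad cube.}
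Let $\Sigma=f(\Gamma_R)$. Let $\pi(x)$ be the vector of coordinates of $\log x$ of weight $1$; this is a Lipschitz homomorphism with kernel $[G,G]$. Extend $\pi\circ f^{-1}$ from $\Sigma$ to an $O(1)$-Lipschitz map $\varphi$ on $\R^Q$. Put $\eta=c/M^2$, where $c$ is the reciprocal of a large constant integer. Call a dyadic cube $q\subset\R^Q$ of side $\ell=\ell(q)$ \emph{bad} if it meets $\Sigma$ and its closed concentric triple $3q$ has one of the following properties:
\begin{itemize}
\item[(a)] some point of $3q$ is at distance at least $\eta\ell$ from $\Sigma$;
\item[(b)] no affine map approximates $\varphi$ within $\eta\ell$ on $3q$.
\end{itemize}

We claim that for $x$ and $j$ as in \eqref{good}, the dyadic cube $q\ni f(x)$ of side $\ell=M2^j$ is bad. Note that $\eta\ell\ge1$, because $R$ is large. Suppose that $q$ is not bad. The segment from $f(x)$ to $f(xz_j)$ lies in $3q$, and $\varphi$ equals $\pi(x)$ at both ends. As (b) fails, $|\varphi-\pi(x)|\le2\eta\ell$ along the segment. Divide it into $1/\eta$ equal parts. As (a) fails, we obtain points $x=x_0,\dots,x_{1/\eta}=xz_j$ of $\Gamma_R$ with
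\[
d(x_i,x_{i+1})\le3\eta\ell,\qquad|\pi(x_i)-\pi(x)|\lesssim\eta\ell .
\]
Moving each intermediate point by $O(\eta\ell)$ gives a chain $(y_i)$ in $x[G,G]$ from $x$ to $xz_j$, with $\|y_i^{-1}y_{i+1}\|\lesssim\eta\ell$.

Put $r=\sqrt\eta\,\ell=\sqrt c\,2^j\ge1$, and consider the $1$-flat frame $Y=(r^{w_l}X_l)_l$. The elements $y_i^{-1}y_{i+1}$ have no coordinates of weight $1$, so $d_Y(y_i,y_{i+1})\lesssim(\eta\ell/r)^2=\eta$. Thus $d_Y(e,z_j)\lesssim1$, and \eqref{log} gives $2^j\asymp\|z_j\|\lesssim\sqrt c\,2^j$. For small $c$ this is a contradiction.

\smallskip\noindent\emph{Step 3: counting bad cubes.}
For every dyadic cube $q_0$,
\begin{equation}\label{carleson}
\sum_{q\subset q_0,\ q\text{ bad}}|q|\le W|q_0|,\qquad\text{where }W\asymp\eta^{-Q-2}.
\end{equation}
Indeed, if (a) holds, then $3q$ contains a point at distance exactly $\eta\ell$ from $\Sigma$. On the ball of radius $\eta\ell/2$ about it, the distance to $\Sigma$ lies in $[\eta\ell/2,3\eta\ell/2]$. These balls have bounded overlap and lie in $5q_0$, so such cubes contribute $O(\eta^{-Q}|q_0|)$.

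For (b) we use Dorronsoro's theorem \cite{Dor} in its standard local form: for a Lipschitz map $\varphi$ on $\R^Q$,
\[
\sum_{q\subset q_0}\ell(q)^{-2}\min_{\alpha\text{ affine}}\int_{3q}|\varphi-\alpha|^2\lesssim\operatorname{Lip}(\varphi)^2|q_0| .
\]
The minimizer $\alpha$ is $O(1)$-Lipschitz. If (b) holds, then $|\varphi-\alpha|\ge\eta\ell/2$ on a subset of $3q$ of volume $\gtrsim\eta^Q|q|$. So the term of $q$ is $\gtrsim\eta^{Q+2}|q|$, and \eqref{carleson} follows.

By \eqref{carleson}, the points lying in more than $2W$ bad subcubes of $q_0$ fill at most half of $q_0$. Iterate this in the maximal dyadic cubes at which that count is first exceeded, as in the John--Nirenberg lemma. It follows that the points lying in at least $J/4$ bad subcubes fill a fraction $O(e^{-c'J/W})$ of $q_0$, where $c'>0$ is a constant.

The set $\Sigma$ and all the cubes found in Step 2 lie in $2^Q$ dyadic cubes of side $O(LR)$. The unit dyadic cubes containing a point $f(x)$, with $x$ as in \eqref{good}, have total volume $\gtrsim R^Q$, since $\Sigma$ is $1$-separated. Each of them lies in at least $J/4$ bad cubes. Hence $R^Q\lesssim(LR)^Qe^{-c'J/W}$, and so
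\[
M^{2Q+4}\asymp W\gtrsim\frac{\log R}{\log\log R}.
\]
Since $L\asymp M\sqrt{\log R}$, the theorem follows.
\end{proof}

\end{document}
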